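# CHARACTER TABLES OF FINITE REDUCTIVE GROUPS: CHANGING $q$ TO $-q$

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $G$ be a connected reductive group over a finite field $F_q$ of good characteristic. We write every value of every irreducible character of $G(F_q)$ as a polynomial in $\sqrt q$. We show that changing $q$ to $-q$ in these polynomials gives, up to a sign depending only on the character, character values of the Ennola twist of $G$ over infinitely many finite fields. This extends a theorem of Deligne and Lusztig from unipotent characters at semisimple elements to the whole character table.

## Introduction

**0.1.** Let $G$ be a connected reductive group over $\bar F_p$ and let $F$ be the Frobenius map of an $F_q$-structure on $G$. Let $X,Y,\Phi,W,r$ be the character lattice, the cocharacter lattice, the set of roots, the Weyl group and the rank. Then $F$ acts on $Y$ as $q\delta$, where $\delta$ has finite order and preserves a base of the root system. We assume that

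(a) $p$ is good for $G$ and $X/\mathbf Z\Phi$ has no $p$-torsion.

The second condition can be achieved by dividing $G$ by an infinitesimal central subgroup. This does not change $G^F$.

In §1 we attach to a class function $f$ on $G^F$ and to $g\in G^F$ two polynomials $P_{f,g}(v)$ and $z_g(x)$ such that
$$P_{f,g}(\sqrt q)=f(g),\qquad z_g(q)=|Z_G(g)^F|.$$

**0.2.** Ennola [En63] conjectured that the character table of $U_n(q)$ is obtained from that of $GL_n(q)$ by changing $q$ to $-q$. This was proved in [HS77] for large $p$ and in [Ka85] in general. For other groups the analogous property is known for Green functions (see [BS84], [S87]) and for unipotent degrees [BMM93].

For split groups whose longest Weyl group element $w_0$ is $-1$, Deligne and Lusztig [DL25a] defined an involution $m\mapsto m^!$ on the labels of the unipotent characters $\xi_m$. In [DL25b] they proved
$$P_{m^!,z^!}(x)=(-1)^{A_c}P_{m,z}(-x).$$
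Here $c$ is the family of $m$, $A_c$ is the degree of the dimension polynomial, and $P_{m,z}$ gives the values of $\xi_m$ at semisimple elements of type $z$.

All these results involve only linear combinations of Deligne–Lusztig characters. In general such combinations do not span the class functions, and we know of no earlier general result about the remaining part of the table. Also, as the example of $G_2$ in [DL25b, 0.3] shows, $z^!$ need not be the type of an element of the same finite group. We therefore allow the characteristic to change.

**0.3.** Fix $\epsilon=\pm1$ and $\eta\in\mathbf C$ with $\eta^2=\epsilon$. For a prime $q'$, let $G'$ be the group over $\bar F_{q'}$ with the root datum of $G$ and with a Frobenius map $F'$ acting on $Y$ as $\epsilon q'\delta$. For $\epsilon=-1$ this is the Ennola twist of $G$. For $w\in W$ let $T_w\subset G$ and $T'_w\subset G'$ be maximal tori on whose cocharacters the Frobenius maps act as $qw\delta$ and $\epsilon q'w\delta$.

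Let $\pi$ be the set of primes $\neq p$ dividing $|G^F|$. Let $cl_\pi(G'^{F'})$ be the set of conjugacy classes whose semisimple part is a $\pi$-element. Let $\mathrm{Irr}_\pi(G'^{F'})$ be the set of irreducible constituents of the Deligne–Lusztig characters $R_{T'_w}(\psi)$ for which the order of $\psi$ is a $\pi$-number.

**Theorem 0.4.** *Let $n$ be an integer prime to $p$. There is a set $\mathcal P$ of primes $q'\equiv\epsilon q \pmod n$, of positive density, such that for each $q'\in\mathcal P$ there are bijections*
$$cl(G^F)\to cl_\pi(G'^{F'}),\ g\mapsto g',\qquad \mathrm{Irr}(G^F)\to\mathrm{Irr}_\pi(G'^{F'}),\ \chi\mapsto\chi',$$
*and signs $\epsilon_\chi$ with the following properties.*

(a) *For all $\chi$ and all $g$ we have $P_{\chi',g'}(v)=\epsilon_\chi P_{\chi,g}(\eta v)$.*

(b) *We have $z_{g'}(x)=\epsilon^r z_g(\epsilon x)$. The class $g'$ is semisimple (resp. unipotent) if and only if $g$ is.*

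(c) *The group $T_w^F$ is identified with the $\pi$-part of $T_w'^{F'}$, and for every character $\psi$ of this group we have $\langle\chi',R_{T'_w}(\psi)\rangle=\epsilon_\chi\langle\chi,R_{T_w}(\psi)\rangle$.*

Thus for $\epsilon=-1$ one polynomial $P=P_{\chi,g}$ satisfies
$$\chi(g)=P(\sqrt q),\qquad \chi'(g')=\epsilon_\chi P(\sqrt{-q'})\quad\text{for all }q'\in\mathcal P.$$
For $\epsilon=1$ the theorem says that $P$ gives character values of groups of the same type as $G$ over infinitely many fields. No condition is imposed on $q$, on $w_0$, or on the connectedness of the centre. The case of unipotent characters is compared with [DL25b] in 4.8.

**0.5.** The geometric part of the proof is Theorem 2.2. It states that conjugation with respect to the compact form acts trivially on the stalks of intersection cohomology complexes on the nilpotent cone. We deduce it from Kronheimer's theorem [Kr90]. Hyperkähler rotations were used to compare involutions by Vergne [V95] and by Chen and Nadler [CN20].

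In §3 we multiply a Frobenius element by this conjugation and apply Chebotarev's theorem. In §4 we recognize the resulting class functions as irreducible characters by Brauer's theorem, as Kazhdan did for other functions in [Kz77]. The scalars relating almost characters to character sheaves are never needed.

Groups over fields of $\ell$-adically close cardinality were compared in [BMO12] (for fusion systems, including the change of sign) and in [Et26] (for unipotent modular representations). Congruences and bounds on denominators are combined for a different purpose in [G26].

**0.6.** Theorem 0.4 as stated fails for bad $p$. For example, $G_2(q)$ has 8 unipotent classes if $p=2$, 9 if $p=3$, and 7 otherwise. We do not prove a substitute in bad characteristic, where [DL25b] still applies to semisimple elements. Our set $\mathcal P$ is defined by a Frobenius class in a number field; we do not prove that a congruence condition suffices.

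**0.7.** We write $cl(\mathcal G)$ for the set of conjugacy classes of a group $\mathcal G$, and $Z^0(\cdots)$ for a connected centralizer. We fix a prime $l\ne p$ and identify $\bar{\mathbf Q}_l$ with $\mathbf C$. The ring of algebraic integers is $\bar{\mathbf Z}$. Square roots of positive numbers are positive.

## 1. The polynomials $P_{f,g}(v)$

**1.1.** Until 4.7 we also assume that $Y/\mathbf Z\Phi^\vee$ has no $p$-torsion; the definitions in 1.2 and 1.3 do not need this. Then $p$ is pretty good, in the sense of [He13], for $G$ and for its connected reductive subgroups of maximal rank.

Let $\pi_0$ be the finite set of primes that are not pretty good for the root datum. We fix a $\pi_0$-number $N$, depending only on the root datum, which is divisible by the orders of the component groups of:

- centralizers of semisimple elements $\sigma$ of $G$;
- centres of Levi subgroups of $Z^0(\sigma)$;
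- centralizers of unipotent elements in $Z^0(\sigma)$.

In this section $\sigma\in G^F$ is semisimple and $H=Z^0(\sigma)$. Functions on the unipotent elements of $H^F$ are extended by zero. Everything applies to $G'$ as well.

**1.2.** Let $I(H)$ be the set of pairs $\iota=(\mathcal O,\mathcal E)$ consisting of a unipotent class of $H$ and an irreducible equivariant local system on it. Let $\mathcal K_\iota=IC(\bar{\mathcal O},\mathcal E)$, with $\mathcal E$ in degree $0$. The generalized Springer correspondence [L84b] attaches to $\iota$ a Levi subgroup $M$ carrying a cuspidal pair. If $d$ is the dimension of the centre of $M$, we put
$$b_\iota=(\dim H-\dim\mathcal O-d)/2.$$

For $\iota\in I(H)^F$ choose an isomorphism $F^*\mathcal K_\iota\to\mathcal K_\iota$ which has finite order on the stalks of $\mathcal E$ at rational points. By [L86, 24.6–24.8], $\mathcal K_\iota$ has no odd cohomology, and the eigenvalues of $F$ on $\mathcal H^{2i}_u\mathcal K_\iota$ are $q^i$ times roots of unity. We put

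(a) $\quad\mathcal X_\iota(u;v)=\sum_i q^{-i}\,\mathrm{tr}(F,\mathcal H^{2i}_u\mathcal K_\iota)\,v^{2i+2b_\iota}\in\bar{\mathbf Z}[v].$

This is well defined up to a root of unity independent of $u$. The functions $\mathcal X_\iota(u)=\mathcal X_\iota(u;\sqrt q)$ form a basis of the unipotently supported class functions on $H^F$.

Given a class function $f$ on $G^F$, write $f(\sigma u)=\sum_\iota c_\iota\mathcal X_\iota(u)$ for $u$ unipotent, and define

(b) $\quad P_{f,\sigma u}(v)=\sum_\iota c_\iota\mathcal X_\iota(u;v).$

By transport of structure this depends only on $f$ and on the class of $\sigma u$.

**1.3.** Let $Z$ be a linear algebraic group over $F_q$ with unipotent radical $U$. Let $z_Z(x)$ be the product of $|(Z/Z^0)^F|\,x^{\dim U}$ and the order polynomial of $Z^0/U$. Then $z_Z(q)=|Z^F|$, and for real $x<-1$ the sign of $z_Z(x)$ is $(-1)^{\dim Z}$. We put $z_g=z_{Z_G(g)}$. Note that $\dim Z_G(g)\equiv r\pmod 2$.

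**1.4.** Let $J(H)$ be the set of pairs $\mu=(M,\iota_0)$, where $M$ is an $F$-stable Levi subgroup of $H$ and $\iota_0\in I(M)^F$ is cuspidal. Let $Z_\mu$ be the connected centre of $M$ and let $n_\mu=|N_H(M)^F/M^F|$. We recall the properties of the generalized Green functions $Q_\mu$; see [L86, §24] and [DLM03].

We normalize $Q_\mu$, up to a root of unity, as the function induced geometrically from $\mathcal X_{\iota_0}$. It is a linear combination of functions $\mathcal X_\iota$ with $2b_\iota\equiv r-\dim Z_\mu\pmod 2$. The same combination of the polynomials 1.2(a) is denoted by $Q_\mu(u;v)$. The $Q_\mu$ with $\mu\in J(H)/H^F$ form a basis of the span of the $\mathcal X_\iota$, and

(a) $\quad\displaystyle\sum_u\frac{Q_\mu(u;v)\,\bar Q_\nu(u;v)}{z_{Z_H(u)}(v^2)}=\delta_{\mu\nu}\frac{n_\mu}{z_{Z_\mu}(v^2)}.$

Here $u$ runs over the unipotent classes of $H^F$ and the bar conjugates coefficients. This is the usual orthogonality relation. It holds identically in $v$ because it holds for infinitely many powers of $F$.

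We define $c_f(\sigma,\mu)$ by
$$f(\sigma u)=\sum_{\mu\in J(H)/H^F}c_f(\sigma,\mu)\,Q_\mu(u)/n_\mu .$$
If $M$ is not a torus then $Q_\mu(1;v)=0$. If $M=T$ is a torus then $Q_\mu$ is the Green function $Q_T$ of [DL76] (see [S95]), and the character formula gives

(b) $\quad c_f(\sigma,T)=\sum_\psi\langle f,R_T(\psi)\rangle\,\psi(\sigma).$

The Springer sheaf has stalk $H^*(H/T)$ at $1$, and its automorphisms act faithfully on this stalk. This gives the following description.

(c) $Q_T(u;v)$ is given by 1.2(a), with $b_\iota$ omitted, for the unique $F$-structure on the Springer sheaf which induces the natural action of $F$ on $H^*(H/T)$.

Finally, by [L90, 1.14]:

(d) if $p$ is large, then $Q_\mu=R_M^H(\mathcal X_{\iota_0})$, where $R_M^H$ is Lusztig induction.

**1.5.** We show:

(a) If $f$ is a character, the coefficients $c_\iota$ in 1.2(b) lie in $N^{-1}\bar{\mathbf Z}$.

We use Lusztig's formula for generalized Gelfand–Graev characters [L92, §7], in the form given in [DLM03, §6]. By [T16, 11.13] it holds when $p$ is acceptable for $H$. This is the case here, since $p$ is pretty good and a Levi subgroup with a factor $A_{k-1}$, $p\mid k$, has no cuspidal pair.

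The formula provides a permutation $\kappa\mapsto\hat\kappa$ of $I(H)^F$ and, for each $\iota=(\mathcal O,\mathcal E)$, a $\bar{\mathbf Z}$-linear combination $\Gamma_\iota$ of generalized Gelfand–Graev characters with the following property. Let $a_\iota$ be the order of the component group of the centralizer of an element of $\mathcal O$. Then $a_\iota^{-1}\langle\mathcal X_{\hat\kappa},\Gamma_\iota\rangle$ is an algebraic integer. It is a root of unity if $\kappa=\iota$, and otherwise it vanishes unless $\mathcal O$ lies in the boundary of the class of $\kappa$.

The matrix of these numbers is therefore invertible over $\bar{\mathbf Z}$. Generalized Gelfand–Graev characters are induced from $p$-subgroups $U\subset H^F$. On such a subgroup $u\mapsto f(\sigma u)$ is a $\bar{\mathbf Z}$-linear combination of characters, since $\sigma$ centralizes $U$. Hence $\langle f(\sigma\,\cdot),\Gamma_\iota\rangle\in\bar{\mathbf Z}$, and (a) follows.

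We show:

(b) $\langle\mathcal X_\iota,\mathcal X_\kappa\rangle$ is integral at every place above $p$.

By the orthogonality relations [L86, 24.3] this number is either $0$ or of the form
$$|W_M|^{-1}\sum_{w\in W_M}\mathrm{tr}(w\delta_1,E)\,\det(q-w\delta_1)^{-1}.$$
Here $W_M=N_H(M)/M$, $\delta_1$ has finite order, $E$ is a representation of $W_M\rtimes\langle\delta_1\rangle$, and the determinant is taken on the cocharacters of the centre of $M$. Expand in powers of $q$. By Molien's formula each coefficient is, up to sign, the trace of $\delta_1$ on a space of $W_M$-invariants, hence an algebraic integer. The series converges $p$-adically. This proves (b).

**1.6.** Assume that $q=p$ is large and that $k$ is a quadratic nonresidue modulo $p$. We show:

(a) $P_{f,\sigma u}(-\sqrt q)=f(\sigma u^k)$.

It suffices to prove that $Q_\mu(u^k)=(-1)^{r-\dim Z_\mu}Q_\mu(u)$. Two-variable Green functions are rational, so $R_M^H$ commutes with $u\mapsto u^k$. By 1.4(d) we may therefore assume that $M=H$.

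Let $\mathfrak m$ be the derived Lie algebra of $M$; its dimension is congruent to $r-\dim Z_\mu$ modulo 2. Let $y$ be the trace function of the cuspidal local system, transferred to $\mathfrak m^F$ by the logarithm. We can normalize it so that its values are sums of roots of unity of order prime to $p$. By [L87] its Fourier transform is $\alpha y$ for a constant $\alpha$, and Fourier inversion gives $\alpha^4=p^{2\dim\mathfrak m}$.

Apply the Galois automorphism which raises $p$-th roots of unity to the power $k$ and fixes the roots of unity of order prime to $p$. It sends $\sqrt p$ to $-\sqrt p$. We obtain $\alpha y(kx)=(-1)^{\dim\mathfrak m}\alpha y(x)$, as required.

## 2. The compact form

**2.1.** In this section $H$ is a connected reductive complex group with Lie algebra $\mathfrak h$, and $\theta$ is an antiholomorphic involution whose fixed group $K$ is compact. Let $\hat H=H\rtimes\mathbf Z/4$, where the generator acts as $\theta$ and is again denoted by $\theta$. Let $e_0,h_0,f_0$ be the standard basis of $\mathfrak{sl}_2$ and let $\nu=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. On $\mathfrak{sl}_2(\mathbf R)$ the maps $\mathrm{Ad}(\nu^{\pm1})$ agree with $x\mapsto-{}^t\bar x$.

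Let $e\in\mathfrak h$ be nilpotent and let $S\subset H$ be a finite subgroup fixing $e$. Choose $\phi:SL_2\to H$ centralizing $S$ with $d\phi(e_0)=e$. The $H$-conjugates of $\theta$ form the symmetric space $H/K$, so one of them, $\theta_1$, commutes with the compact group $S\phi(SU_2)$. Put
$$\theta_{S,e}=\phi(\nu)\theta_1\in H\theta .$$
This element fixes $e$ and commutes with $S$.

The possible $\phi$ are conjugate under $Z^0(S,e)$. For given $\phi$, the possible $\theta_1$ are conjugate under $Z^0(S,\phi)$. Hence $\theta_{S,e}$ is well defined modulo $Z^0(S,e)$. It also serves for any subgroup of $S$ in place of $S$. Moreover:

(a) $\theta_{S,e}$ commutes with a maximal compact subgroup of the centralizer of $(S,e)$.

We write $\theta_e$ when $S=1$. If $A(e)$ is the component group of $Z_H(e)$, then by (a) the stabilizer of $e$ in $\hat H$ has component group $A(e)\times\langle\theta_e\rangle$.

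We now regard the complexes $\mathcal K_\iota$ as complexes on the nilpotent cone.

**Theorem 2.2.** *Each $\mathcal K_\iota$ has an $\hat H$-equivariant structure such that, for every nilpotent $e$, the element $\theta_e$ acts as the identity on $\mathcal H^*_e\mathcal K_\iota$.*

**2.3.** We may assume that $H$ is semisimple. Let $\phi_\pm:SL_2\to H$ be homomorphisms taking $SU_2$ into $K$, and let $e_\pm,h_\pm,f_\pm$ be the images of $e_0,h_0,f_0$. Let $\mathcal O$ be the orbit of $e_-$ and let $\mathcal S=e_++\ker\mathrm{ad}f_+$. The element $\theta_+=\phi_+(\nu)\theta$ fixes $e_+,h_+,f_+$, so it preserves $\mathcal S$.

Let $\mathcal M$ be the space of paths $\rho(t)$, $t\in\mathbf R$, of linear maps $\mathfrak{su}_2\to\mathrm{Lie}\,K$ such that
$$\dot\rho([x,y])=2[\rho(x),\rho(y)]-2\rho([x,y]),\qquad\rho(+\infty)=d\phi_+,\qquad\rho(-\infty)\in\mathrm{Ad}(K)\,d\phi_- .$$
Extend $\rho$ complex linearly and put $\alpha=\rho(h_0)$, $\beta=\rho(e_0)$. The following is [Kr90, Theorem 1], together with the construction of the map given in its proof.

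(a) We have $\beta(t)\in\mathcal O$ for $-\infty\le t<\infty$. There is a unique path $k_\rho:\mathbf R\to H$, tending to $1$ at $+\infty$, such that
$$\mathrm{Ad}(k_\rho)\alpha+\dot k_\rho k_\rho^{-1}=h_+,\qquad\mathrm{Ad}(k_\rho(0))\beta(0)\in\mathcal S .$$
The map $\rho\mapsto\mathrm{Ad}(k_\rho(0))\beta(0)$ is a diffeomorphism $\mathcal M\to\mathcal O\cap\mathcal S$.

The convergence at both ends is exponential, locally uniformly in $\rho$. Hence $k_\rho(0)$ and the path $\beta|_{[-\infty,0]}$ depend continuously on $\rho$.

**2.4.** Let $\tilde{\mathcal O}=H/Z^0(e_-)$, a Galois covering of $\mathcal O$ with group $A(e_-)$. Let $\hat H$ act on it so that $\phi_-(\nu)\theta$ fixes the base point. Thus $\theta$ acts by $x\mapsto\theta(x)\phi_-(\nu)^{-1}$. Let $\tilde{\mathcal S}$ be the inverse image of $\mathcal O\cap\mathcal S$ in $\tilde{\mathcal O}$. We show:

(a) the action of $\theta_+$ on $\tilde{\mathcal S}$ is homotopic to the identity.

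Let $K_-$ be the centralizer of $\phi_-$ in $K$; its component group is $A(e_-)$. Let $\tilde{\mathcal M}$ be the space of pairs $(\rho,x)\in\mathcal M\times K/K_-^0$ with $\rho(-\infty)=\mathrm{Ad}(x)d\phi_-$.

Given $(\rho,x)$, lift $\beta|_{[-\infty,0]}$ to a path in $\tilde{\mathcal O}$ starting at $x$, and apply $k_\rho(0)$ to its end point. This defines a continuous $A(e_-)$-equivariant map $\tilde{\mathcal M}\to\tilde{\mathcal S}$ over the diffeomorphism 2.3(a). It is therefore a homeomorphism.

The group $SU_2$ acts on $\tilde{\mathcal M}$ by
$$y\cdot(\rho,x)=\big(\mathrm{Ad}\phi_+(y)\circ\rho\circ\mathrm{Ad}(y)^{-1},\ \phi_+(y)\,x\,\phi_-(y)^{-1}\big).$$
Take $y=\nu$. Since $\rho$ intertwines $x\mapsto-{}^t\bar x$ with $\theta$, the paths $\alpha,\beta$ are replaced by $\theta_+(\alpha),\theta_+(\beta)$. By uniqueness, $k_\rho$ is replaced by $\theta_+k_\rho\theta_+^{-1}$. The point $x\in\tilde{\mathcal O}$ is replaced by $\theta_+(x)$.

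So our homeomorphism carries the action of $\nu$ to that of $\theta_+$. As $SU_2$ is connected, (a) follows.

**2.5.** Call an $\hat H$-equivariant complex on a locally closed union of nilpotent orbits *standard* if every $\theta_e$ acts trivially on its stalk cohomology at $e$. Standard complexes are stable under restriction and truncation. They are also stable under cones, since $\theta_e$ has finite order. By 2.1, every $H$-equivariant local system $\mathcal E$ on an orbit $\mathcal O$ has a unique standard structure.

Let $j$ be the inclusion of $\mathcal O$. The slice $\mathcal S$ is transverse to the orbits and is contracted to $e_+$ by a $\mathbf C^*$-action. Hence the stalk of $Rj_*\mathcal E$ at $e_+$ is $H^*(\mathcal O\cap\mathcal S,\mathcal E)$. For irreducible $\mathcal E$ this is a $\theta_+$-equivariant summand of $H^*(\tilde{\mathcal S})$. Every nilpotent element is conjugate to some $e_+$, so 2.4(a) shows that $Rj_*\mathcal E$ is standard.

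Now let $\mathcal K$ be standard and let $\mathcal O$ be open in its support. The cone of $\mathcal K\to Rj_*j^*\mathcal K$ is standard and has smaller support. By induction, the standard complexes are generated by the complexes $Rj_*\mathcal E$. Hence they are stable under direct image by open inclusions.

Since $\mathcal K_\iota$ is obtained from $\mathcal E$ by such direct images and truncations, Theorem 2.2 is proved.

## 3. Changing the characteristic

From now on we enlarge $\pi$ so that it contains $\pi_0$, and we assume that $n$ is divisible by
$$(N|G^F|_{p'})^2\prod_{\ell\in\pi}\ell .$$
If $q'\equiv\epsilon q\pmod n$ then $|G'^{F'}|\equiv\pm|G^F|\pmod n$. So the added primes do not divide $|G'^{F'}|$, and the statement of 0.4 is unchanged.

**Proposition 3.1.** *There is a set $\mathcal P$ of large primes $q'\equiv\epsilon q\pmod n$, of positive density, such that for each $q'\in\mathcal P$ there is a bijection $cl(G^F)\to cl_\pi(G'^{F'})$, $g\mapsto g'$, with the following properties.*

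(a) *It matches semisimple classes with semisimple classes, and $1'=1$. Let $\sigma,\sigma'$ be corresponding semisimple elements, with connected centralizers $H,H'$. There are bijections $u\mapsto u'$ between the unipotent classes of $H^F$ and of $H'^{F'}$, and $\iota\mapsto\iota'$ from $I(H)^F$ to $I(H')^{F'}$, such that $(\sigma u)'=\sigma'u'$ and*
$$\mathcal X_{\iota'}(u';v)=\zeta_\iota\,\mathcal X_\iota(u;\eta v),$$
*where $\zeta_\iota$ is a root of unity.*

(b) *We have $z_{g'}(x)=\epsilon^rz_g(\epsilon x)$. The same holds for the centralizers of $u$ in $H$ and of $u'$ in $H'$.*

(c) *Let $u\in G^F$ be unipotent and let $S\subset Z_G(u)^F$ be a subgroup of order prime to $p$. There are a unipotent element $u'$ and an embedding $s\mapsto s'$ of $S$ into $Z_{G'}(u')^{F'}$ such that $(su)'$ is the class of $s'u'$ for all $s\in S$.*

(d) *For $w\in W$ there is an isomorphism $\sigma\mapsto\sigma'$ of $T_w^F$ onto the $\pi$-part of $T_w'^{F'}$ for which* (a) *holds and $Q_{T'_w}(u';v)=Q_{T_w}(u;\eta v)$.*

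The proof occupies the rest of this section.

**3.2.** Let $\mathbf G$ be the pinned split group over $\mathbf Z$ with the root datum of $G$, and let $\mathbf T$ be its torus. We use the same letters for their groups of $\bar{\mathbf Q}$-points. We regard $\delta$ as a pinned automorphism. It commutes with the Chevalley involution $\omega$, which inverts $\mathbf T$. Put
$$\Gamma=\langle\delta,\omega\rangle\times\mathrm{Gal}(\bar{\mathbf Q}/\mathbf Q),\qquad\theta=(\omega,\text{complex conjugation})\in\Gamma .$$
Then $\theta$ defines the compact form of $\mathbf G(\mathbf C)$ and fixes the torsion points of $\mathbf T$. Let $\mathrm{cy}:\Gamma\to\mathbf Z_l^*$ be the cyclotomic character. We let $\Gamma$ act on cohomology by pull-back, so that it acts on $H^2(\mathbf P^1)$ by $\mathrm{cy}$.

For $\gamma\in\Gamma$, a *$\gamma$-triple* $(\sigma,e,a)$ consists of:

- a $\pi$-element $\sigma\in\mathbf G$;
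- a nilpotent element $e$ in the Lie algebra of $\mathbf H=Z^0(\sigma)$;
- an element $a$ of the coset $\mathbf G\gamma\subset\mathbf G\rtimes\Gamma$ which fixes $\sigma$ and $e$.

Let $C(\gamma)$ be the set of triples modulo $\mathbf G$-conjugation and multiplication of $a$ by $Z^0(\sigma,e)$.

The objects of §1 have analogues here. The action of $a$ on the component group of the centralizer of $(\sigma,e)$, and on the root datum of its reductive quotient, defines a polynomial as in 1.3.

Fix $\sigma$ and an element $a_0\in\mathbf G\gamma$ fixing it. The pairs $(e,a)$ with $a\in\mathbf Ha_0$, modulo the same equivalence for $\mathbf H$, play the role of the unipotent classes of $H^F$. An isomorphism $a_0^*\mathcal K_\iota\to\mathcal K_\iota$, of finite order on the stalks of $\mathcal E$, gives
$$\mathcal X_\iota(e,a;v)=\sum_i\mathrm{cy}(\gamma)^{-i}\,\mathrm{tr}(a,\mathcal H_e^{2i}\mathcal K_\iota)\,v^{2i+2b_\iota}.$$
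If $\sigma\in\mathbf T$ and $a_0$ normalizes $\mathbf T$, the rule 1.4(c) gives a Green polynomial. We call these sets and polynomials the *data* of $\gamma$.

**3.3.** Let $V\subset\bar{\mathbf Q}$ be a valuation ring with residue field $\bar F_p$. Let $\mathrm{Fr}$ be an element of its decomposition group lifting $x\mapsto x^q$, and put $\gamma=(\delta,\mathrm{Fr})$. In 3.3 and 3.4 we show:

(a) reduction modulo the maximal ideal of $V$ identifies the data of $\gamma$ with the corresponding objects for $(G,F)$; in particular $C(\gamma)=cl_\pi(G^F)$.

The argument applies to any pretty good characteristic outside $\pi\cup\{l\}$, and to any element of $\langle\delta,\omega\rangle$ in place of $\delta$.

Let $\mathfrak o\subset V$ be the unramified henselian discrete valuation ring with residue field $F_q$. Then $\delta$ defines a lift $\mathcal G$ of $G$ to $\mathfrak o$, and the points of $\mathcal G(\mathfrak o)$ are fixed by $\gamma$. We identify the unipotent variety of $G$ with its nilpotent cone by an $F$-equivariant Springer isomorphism.

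Let $\mathcal H$ be the connected centralizer of an element of $\mathcal G(\mathfrak o)$ of order prime to $p$, with Lie algebra $\mathfrak h$. A nilpotent $e\in\mathfrak h(V)$ is *balanced* if $\mathfrak h(V)/[e,\mathfrak h(V)]$ is free. We use the following facts from [P03], [M08], [Ha18], [Co22]; they also hold after unramified extension of $\mathfrak o$.

(i) Any nilpotent element of $\mathfrak h(F_q)$ lifts to a balanced $e\in\mathfrak h(\mathfrak o)$ having a cocharacter $\lambda$ over $\mathfrak o$ which is associated with $e$ in both fibres.

(ii) This gives a dimension-preserving bijection between the geometric nilpotent orbits of the two fibres. Balanced elements with conjugate reductions are conjugate under $\mathcal H(V)$.

(iii) For $e$ as in (i), the centralizer $Z_{\mathcal H}(e)$ is smooth over $\mathfrak o$, and its two geometric fibres have the same component group. The group $Z^0(e,\lambda)$ is reductive over $\mathfrak o$ and gives a Levi factor in each fibre.

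Call a triple *integral* if $\sigma\in\mathbf G(V)$, $e$ is balanced in the Lie algebra of $Z^0(\sigma)$, and $a\in\mathbf G(V)\gamma$. Its reduction is an element of $G$ together with a twist of $F$ fixing it. By Lang's theorem this determines a class of $G^F$.

The classes of $\pi$-elements, and the component groups of their centralizers, are described by $\mathbf T$ and $W$ in the same way in both fibres. By (i)–(iii), the classes of pairs $(\sigma,e)$ and the component groups of their centralizers also agree, compatibly with $\gamma$. Over a stable class of pairs, both $C(\gamma)$ and $cl_\pi(G^F)$ are parametrized by twisted conjugacy classes in this component group.

Hence every triple is equivalent to an integral one, and reduction gives a bijection $C(\gamma)\to cl_\pi(G^F)$. The same argument applies inside $\mathbf H$. By (iii) the polynomials of 1.3 are preserved.

We also note:

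(b) if $u,S$ are as in 3.1(c), there are lifts $e$ of $u$ and $S\to\mathbf G(V)$ such that each $(s,e,\gamma)$, $s\in S$, is an integral triple reducing to $su$.

Indeed, lift $u$ to $e$ by (i) with $\mathcal H=\mathcal G$. Since $Z_{\mathcal G}(e)$ is smooth, $|S|$ is invertible and $\mathfrak o$ is henselian, $S$ lifts to $Z_{\mathcal G}(e)(\mathfrak o)$. The element $e$ is balanced in the fixed space of each $s$, because this space is an $\mathrm{ad}(e)$-stable direct summand.

**3.4.** Let $\Psi$ be the nearby cycles functor from the geometric generic fibre of $\mathfrak h$ to the geometric special fibre. Let $e$ be as in 3.3(i), with reduction $\bar e$. We show:

(a) the natural map $(\Psi\mathcal K_\iota)_{\bar e}\to(\mathcal K_\iota)_e$ is an isomorphism.

Choose a $\lambda$-graded complement $\mathfrak s$ to $[e,\mathfrak h]$; its weights are $\le0$. The action $x\mapsto t^2\mathrm{Ad}(\lambda(t))^{-1}x$ of $\mathbf G_m$ contracts $e+\mathfrak s$ to $e$, and the map $\mathcal H\times(e+\mathfrak s)\to\mathfrak h$ is smooth. So $\Psi$ commutes with restriction of equivariant complexes to $e+\mathfrak s$.

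The restriction of $\mathcal K_\iota$ to $e+\mathfrak s$ is $\mathbf G_m$-equivariant. For a contracting action, restriction to the fixed section is a hyperbolic localization, and this commutes with nearby cycles [R19, 3.3]. This proves (a).

By (a) and 3.3(ii), $\Psi\mathcal K_\iota$ satisfies the support conditions of an intersection cohomology complex. So does its dual, since $\Psi$ commutes with Verdier duality [I94, 4.2]. Thus $\Psi\mathcal K_\iota$ is the complex attached to the corresponding orbit and to the same representation of the component group.

The functor $\Psi$ commutes with parabolic induction, which is composed of smooth pull-backs and a proper direct image. Hence it preserves cuspidal supports, the numbers $b_\iota$, and the Springer sheaf with its stalk at $0$.

Finally, (a) is compatible with the semilinear automorphisms given by integral triples. This completes the proof of 3.3(a).

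**3.5.** We define
$$C(\gamma)\to C(\theta\gamma),\qquad(\sigma,e,a)\mapsto(\sigma,e,\theta_{\langle\sigma\rangle,e}\,a).$$
By 2.1 the element $\theta_{\langle\sigma\rangle,e}$ is defined modulo a connected algebraic group, so we can choose it with coordinates in $\bar{\mathbf Q}$. The map is well defined and bijective. For $\sigma\in\mathbf T$, this element is the element $\theta_e$ of 2.1 for the group $\mathbf H$.

By 2.1(a) it acts trivially on the component group of the centralizer of $(\sigma,e)$. It acts as $-1$ on the characters of a suitable maximal torus of that centralizer. Hence a polynomial $z(x)$ as in 1.3 is changed into $(-1)^rz(-x)$.

Compose the isomorphism $a_0^*\mathcal K_\iota\to\mathcal K_\iota$ with the one given by Theorem 2.2. We use here the comparison of étale and Betti cohomology. The traces on stalks are unchanged, while $\mathrm{cy}(\theta\gamma)=-\mathrm{cy}(\gamma)$. Therefore
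$$\mathcal X_\iota(e,\theta_ea;v)=\eta^{-2b_\iota}\,\mathcal X_\iota(e,a;\eta v)\qquad(\eta^2=-1).$$

The Springer sheaf is a direct sum of shifts of complexes $\mathcal K_\iota$, so it too has a $\theta$-structure which is trivial on all stalks. This is the structure prescribed by 1.4(c). Indeed, $\theta$ acts trivially on $H^*(\mathbf H/\mathbf T)$, since it fixes pointwise the compact flag manifold, which is a deformation retract. So the Green polynomials are transformed by $v\mapsto\eta v$.

**3.6.** Let $\gamma_1=\gamma$ if $\epsilon=1$, and $\gamma_1=\theta\gamma$ if $\epsilon=-1$. We show:

(a) there is a finite Galois extension $E$ of $\mathbf Q$ such that, for $\tau\in\mathrm{Gal}(\bar{\mathbf Q}/E)$, the data of $\gamma_1\tau$ are identified with those of $\gamma_1$. On any finite list of triples prescribed in advance, the identification can be assumed to be $(\sigma,e,a)\mapsto(\sigma,e,a\tau)$.

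The element $\gamma_1$ acts as $q\delta$ on the group of $\pi$-elements of $\mathbf T$. For $w\in W$ the fixed group of $w\gamma_1$ is finite. It does not change when $\gamma_1$ is multiplied by an element $\tau$ fixing sufficiently many roots of unity. So only finitely many classes of pairs $(\sigma,e)$ are involved.

Choose $E$ so that the following are defined over it:

- representatives of these pairs, of the elements of their component groups, and of the triples;
- split maximal tori of the centralizers, and the complexes $\mathcal K_\iota$;
- the prescribed triples, and equivalences between them and the representatives.

Then $a\mapsto a\tau$ identifies the sets of classes and the polynomials of 1.3. We may also assume that $\mathrm{Gal}(\bar{\mathbf Q}/E)$ acts trivially on the stalks of the local systems $\mathcal E$ at the chosen points.

It remains to consider the finitely many continuous functions
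$$\tau\mapsto\mathrm{cy}(\gamma_1\tau)^{-i}\,\mathrm{tr}(a\tau,\mathcal H_e^{2i}\mathcal K_\iota).$$
The eigenvalues involved lie in a fixed finite extension of $\mathbf Q_l$, which contains only finitely many roots of unity.

Suppose that the Galois component of $\gamma_1\tau$ is a Frobenius element at a large prime. Then, by 3.3(a) and 1.2, the value of the function is a sum of boundedly many of these roots of unity. Such $\tau$ are dense, by Chebotarev's theorem. So each function takes finitely many values, and it becomes constant after we enlarge $E$. The same argument applies to the Springer sheaf. This proves (a).

**3.7.** For each of the finitely many pairs $(u,S)$ in 3.1(c), choose lifts as in 3.3(b). Put $a=\gamma$ if $\epsilon=1$ and $a=\theta_{S,e}\gamma$ if $\epsilon=-1$. We include in the list of 3.6(a) the triples $(s,e,a)$, $s\in S$. We also include the $\gamma_1$-triples $(\sigma,0,a_0)$ with $\sigma\in\mathbf T$, taking one $a_0$ above each element of the coset $W\gamma_1$.

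Enlarge $E$ so that it contains the $n$-th roots of unity. Let $\mathcal P$ be the set of sufficiently large primes $q'$ which have a Frobenius element with the same image as $\gamma_1$ in $\mathrm{Gal}(E/\mathbf Q)$. This set has positive density, and its elements satisfy $q'\equiv\epsilon q\pmod n$.

For $q'\in\mathcal P$, the element of $\Gamma$ attached to $(G',F')$ as in 3.3 can be taken to be $\gamma_1\tau$ with $\tau\in\mathrm{Gal}(\bar{\mathbf Q}/E)$. We define $g\mapsto g'$ as the composite
$$cl(G^F)=C(\gamma)\to C(\gamma_1)=C(\gamma_1\tau)=cl_\pi(G'^{F'}).$$
Properties 3.1(a), (b), (d) follow from 3.3(a), 3.5 and 3.6(a).

For 3.1(c), note that $a$ does not depend on $s\in S$, and that the triples $(s,e,a\tau)$ are integral at $q'$ when $q'$ is large. Their reductions give a copy of $S$ and a unipotent element commuting with it, all fixed by one twist of $F'$. Lang's theorem moves them simultaneously into $G'^{F'}$. Proposition 3.1 is proved.

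## 4. Proof of 0.4

**4.1.** Fix $q'\in\mathcal P$ and put $v_0=\sqrt q/\eta$, so that $v_0^2=\epsilon q$. For $\chi'\in\mathrm{Irr}_\pi(G'^{F'})$ define a class function $f=f_{\chi'}$ on $G^F$ by
$$f(g)=P_{\chi',g'}(v_0).$$
By 3.1(a), the coefficients $c_\iota$ of $f$ are those of $\chi'$ multiplied by roots of unity, and

(a) $\quad P_{\chi',g'}(v)=P_{f,g}(\eta v).$

In particular these coefficients lie in $N^{-1}\bar{\mathbf Z}$, by 1.5(a). We shall prove that $f$ is plus or minus an irreducible character.

**4.2.** Let $\chi_1,\chi_2\in\mathrm{Irr}_\pi(G'^{F'})$. We show:

(a) $\quad\langle f_{\chi_1},f_{\chi_2}\rangle=\langle\chi_1,\chi_2\rangle.$

In this subsection all subgroups are subgroups of $G'$, and we write $c_i=c_{\chi_i}(\sigma,\mu)$. By 3.1(b), the left side of (a) is
$$\sum_{g'\in cl_\pi}P_{\chi_1,g'}(v_0)\,\overline{P_{\chi_2,g'}(v_0)}\,/\,|z_{g'}(v_0^2)| .$$
We group the terms by semisimple part and apply 1.4(a) at $v=v_0$. If $\epsilon=-1$, then
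$$\overline{Q_\mu(u;v_0)}=(-1)^{r-\dim Z_\mu}\bar Q_\mu(u;v_0),$$
and this sign is cancelled by the signs of the order polynomials (see 1.3). In both cases we obtain

(b) $\quad\displaystyle\langle f_{\chi_1},f_{\chi_2}\rangle=\sum_\sigma\frac{|H^{F'}|}{|Z_{G'}(\sigma)^{F'}|}\sum_{\mu\in J(H)/H^{F'}}\frac{c_1\bar c_2}{n_\mu\,|z_{Z_\mu}(\epsilon q)|}.$

Here $\sigma$ runs over the classes of $\pi$-elements and $H=Z^0(\sigma)$. The integer $z_{Z_\mu}(\epsilon q)$ divides some $|T_w^F|$, and it is congruent modulo $n$ to $z_{Z_\mu}(q')=|Z_\mu^{F'}|$. Hence

(c) $\quad|z_{Z_\mu}(\epsilon q)|=|Z_\mu^{F'}|_\pi.$

We now compute the right side of (a). Each element of $G'^{F'}$ is uniquely a commuting product $\sigma tu$, where $\sigma$ is a $\pi$-element, $t$ is semisimple of order prime to $\pi$, and $u$ is unipotent. Since $\pi_0\subset\pi$, we have $t\in H$, and $L_1=Z_{G'}(t)$ and $L=Z_H(t)$ are Levi subgroups of $G'$ and $H$.

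Lusztig restriction preserves the span of $\mathrm{Irr}_\pi$. The central element $t$ acts trivially in every member of $\mathrm{Irr}_\pi(L_1^{F'})$. So the character formula [DM91, 12.2, 12.5] gives
$$\chi_i(\sigma tu)={}^*R^{G'}_{L_1}\chi_i(\sigma tu)={}^*R^{G'}_{L_1}\chi_i(\sigma u)={}^*R_L^H\big(\chi_i(\sigma\,\cdot)\big)(u).$$
By 1.4(d) and transitivity of induction, the coefficient of this function at $\mu\in J(L)$ is again $c_i$. The $L^{F'}$-orbit of $\mu=(M,\iota_0)$ has $|L^{F'}|/|N_L(M)^{F'}|$ elements. Hence 1.4(a), applied to $L$, gives
$$\sum_{u\in L^{F'}\text{ unipotent}}\chi_1(\sigma tu)\overline{\chi_2(\sigma tu)}=\sum_{\mu\in J(L)}|M^{F'}|\,\frac{c_1\bar c_2}{|Z_\mu^{F'}|}.$$

Now sum over $t$. A given $\mu\in J(H)$ lies in $J(L)$ exactly when $t$ is central in $M$. As $\pi_0\subset\pi$, this means that $t\in Z_\mu$, and there are $|Z_\mu^{F'}|/|Z_\mu^{F'}|_\pi$ such $t$. The sum over $t$ and $u$ is therefore
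$$\sum_{\mu\in J(H)}|M^{F'}|\frac{c_1\bar c_2}{|Z_\mu^{F'}|_\pi}=|H^{F'}|\sum_{\mu\in J(H)/H^{F'}}\frac{c_1\bar c_2}{n_\mu|Z_\mu^{F'}|_\pi}.$$
Sum over $\sigma$ and divide by $|G'^{F'}|$. By (c) the result is the right side of (b). This proves (a).

**4.3.** Let $f=f_{\chi'}$ and $\chi\in\mathrm{Irr}(G^F)$. We show:

(a) $\quad\langle f,\chi\rangle\in\bar{\mathbf Z}.$

Let $\mathfrak O$ be a valuation ring of $\bar{\mathbf Q}$ with residue characteristic $\ell$. We must show that $\langle f,\chi\rangle\in\mathfrak O$.

Suppose that $\ell\notin\pi$ and $\ell\ne p$. Then $N$ and $|G^F|$ are units in $\mathfrak O$, and $f$ takes values in $\mathfrak O$ by 4.1. The assertion follows.

Suppose that $\ell=p$. Then $\langle f,\chi\rangle$ is a sum, over the semisimple classes $\sigma$, of the inner products of $f(\sigma\,\cdot)$ and $\chi(\sigma\,\cdot)$ over the unipotent elements of $H^F$, each divided by $|Z_G(\sigma)^F/H^F|$. These indices and $N$ are prime to $p$. The assertion follows from 4.1 and 1.5(a), (b).

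Suppose finally that $\ell\in\pi$. By Brauer's induction theorem, it suffices to show that $f$ is an $\mathfrak O$-linear combination of characters on each subgroup $\langle x\rangle\times D$, where $D$ is an $\ell$-group and $x$ has order prime to $\ell$. The order of $\langle x\rangle$ is a unit, so it suffices to consider the functions $y\mapsto f(xy)$ on $D$, for all such $x$. Taking $S=\langle x_s\rangle\times D$ and $u=x_u$, we are reduced to the following statement.

(b) For $u,S$ as in 3.1(c), the function $s\mapsto f(su)$ is an $\mathfrak O$-linear combination of characters of $S$.

Put $n_0=N|G^F|_{p'}$. The product $(v_0-\sqrt{q'})(v_0+\sqrt{q'})=\epsilon q-q'$ is divisible by $n_0^2$. So for one choice of sign we have $v_0\equiv\pm\sqrt{q'}$ modulo $n_0\mathfrak O$. The polynomials $P_{\chi',s'u'}$ have coefficients in $N^{-1}\bar{\mathbf Z}$. Using 3.1(c) and 1.6(a), we get
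$$f(su)=P_{\chi',s'u'}(v_0)\equiv P_{\chi',s'u'}(\pm\sqrt{q'})=\chi'(s'u'^k)\pmod{|S|\,\mathfrak O},$$
where $k$ is $1$ or a fixed nonresidue modulo $q'$, according to the sign.

The right side is a $\bar{\mathbf Z}$-linear combination of characters of $S$, since $u'^k$ commutes with the image of $S$. Any function with values in $|S|\mathfrak O$ is an $\mathfrak O$-linear combination of characters of $S$. This proves (b), and hence (a).

**4.4.** The numbers $\langle f,\chi\rangle$ are cyclotomic integers, and the squares of their absolute values add up to $1$ by 4.2(a). The same is true of all their Galois conjugates. By Kronecker's theorem, exactly one of them is nonzero, and it is a root of unity. Thus $f=\epsilon_\chi\chi$ for some $\chi\in\mathrm{Irr}(G^F)$ and some root of unity $\epsilon_\chi$.

By 1.4(b), (c) we have $P_{\chi',1}\in\mathbf Q[v^2]$. So $f(1)$ is rational and $\epsilon_\chi=\pm1$.

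By 4.2(a), the resulting map $\mathrm{Irr}_\pi(G'^{F'})\to\mathrm{Irr}(G^F)$ is injective. Now 4.1(a) gives 0.4(a), and 0.4(b) is contained in 3.1.

**4.5.** We show that this map is surjective. Since $|\mathrm{Irr}(G^F)|=|cl_\pi(G'^{F'})|$, it suffices to show that the restrictions of the characters in $\mathrm{Irr}_\pi(G'^{F'})$ span the functions on $cl_\pi(G'^{F'})$. We use the argument of [GH91].

Take any irreducible character of $G'^{F'}$, and let $t$ be the part prime to $\pi$ of its semisimple label in the dual group. The centralizer of $t$ is a Levi subgroup, since $\pi_0\subset\pi$; let $L\subset G'$ be dual to it. By [DM91, 13.25, 13.30] the character equals $\pm R_L^{G'}(\hat t\,\chi_0)$. Here $\chi_0\in\mathrm{Irr}_\pi(L^{F'})$, and $\hat t$ is a linear character of order prime to $\pi$ and to $q'$.

By the character formula, this agrees on $cl_\pi$ with $\pm R_L^{G'}(\chi_0)$, which lies in the span of $\mathrm{Irr}_\pi(G'^{F'})$. This proves surjectivity.

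**4.6.** Let $\sigma\in T_w^F$. By 1.4(a),
$$c_\chi(\sigma,T_w)=z_{T_w}(v^2)\sum_uP_{\chi,\sigma u}(v)\,\bar Q_{T_w}(u;v)/z_{Z_H(u)}(v^2).$$
The same formula holds in $G'$. Using 0.4(a) and 3.1(b), (d), we get
$$c_{\chi'}(\sigma',T'_w)=\epsilon_\chi c_\chi(\sigma,T_w).$$
Only characters $\psi$ whose order is a $\pi$-number occur in 1.4(b) for $\chi'$. So 0.4(c) follows from the linear independence of the characters of $T_w^F$.

**4.7.** We remove the extra assumption made in 1.1. Choose, compatibly with $\delta$, an extension $\tilde G$ of $G$ by a central torus $Z_1$ such that the derived group of $\tilde G$ is simply connected. By 0.1(a), $p$ is pretty good for $\tilde G$, so the theorem holds for $\tilde G$. As at the beginning of §3, the corresponding enlargement of $\pi$ has no effect on $G'$.

We have $G^F=\tilde G^F/Z_1^F$ and $G'^{F'}=\tilde G'^{F'}/Z_1'^{F'}$. The group $Z_1^F$ is identified with the $\pi$-part of $Z_1'^{F'}$, and the bijection constructed in §3 commutes with translation by this group. Hence it descends to a bijection $cl(G^F)\to cl_\pi(G'^{F'})$.

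By 0.4(c), $\chi$ is trivial on $Z_1^F$ if and only if $\chi'$ is trivial on $Z_1'^{F'}$. So the bijection of characters descends too. Inflation preserves the polynomials 1.2(b) and the Deligne–Lusztig characters.

Finally, $z_g=k\,z_{\tilde g}/z_{Z_1}$, where $\tilde g$ lifts $g$ and $k$ is the number of elements of $Z_1^F$ fixing the class of $\tilde g$. This number is the same for $g'$. Theorem 0.4 is proved.

**4.8.** Assume that $G$ is simple and split, that $w_0=-1$, and that $\epsilon=-1$. Then $G'$ is split and $T'_w$ is a torus of type $ww_0$. By 0.4(c), $\chi\mapsto\chi'$ restricts to a bijection between the sets of unipotent characters. Comparing the leading coefficients in 0.4(a) for $g=1$, we see that $\epsilon_\chi=(-1)^{A_c}$ for $\chi$ in the family $c$.

By 0.4(c) and [DL25a, 0.4], the multiplicities of $(\xi_m)'$ in the Deligne–Lusztig characters are those which [L84a, 4.23] prescribes for the label $m^!$. We may therefore give it this label. Then

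(a) $\quad P_{\xi_{m^!},\,g'}(v)=(-1)^{A_c}P_{\xi_m,\,g}(\sqrt{-1}\,v)\quad$ for every $g\in G^F$.

In classical types the multiplicities determine the label. In exceptional types they leave a few ambiguities, and we make no claim about how our labelling compares there with the one by eigenvalues of Frobenius.

If $g$ is semisimple of type $z$, then 1.4(b), (c) and the computation in [DL25b, §2] give $P_{\xi_m,g}(v)=P_{m,z}(v^2)$. By 3.1(d), the element $g'$ has type $z^!$. For such $g$, (a) is the identity of [DL25b, 1.12].
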